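# Anomalous dissipation at fixed viscosity for the forced Navier–Stokes equations, and a statistical solution that is not projected

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Leray–Hopf solution of the three-dimensional Navier–Stokes equations, with force in the standard class $L^2(0,T;V')$, that violates the energy equality. It starts from rest and is smooth until time $T$, when all of its kinetic energy concentrates at one point and disappears. In the same class of forces we construct a Foias–Prodi statistical solution that is not the projection of any measure on Leray–Hopf trajectories.

## 1. Introduction

Let $\Omega$ be $\mathbb R^3$, $\mathbb T^3$ (with zero-mean fields), or a smooth bounded domain (with the no-slip condition). Let $H$ and $V$ be the usual spaces of divergence-free $L^2$ and $H^1$ fields, and write $\|\cdot\|$ for the $L^2$ norm. Consider
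$$\partial_tu+\operatorname{div}(u\otimes u)-\nu\Delta u+\nabla p=f,\qquad \operatorname{div}u=0,\qquad f\in L^2(0,T;V').$$
An *energy-class solution* is a weak solution in $C_w([0,T];H)\cap L^2(0,T;V)$. It is a *Leray–Hopf solution* if
$$\tfrac12\|u(t)\|^2+\nu\int_{t'}^t\|\nabla u\|^2\le \tfrac12\|u(t')\|^2+\int_{t'}^t\langle f,u\rangle \tag{1}$$
for $t'=0$ and almost every $t'$, and all $t\ge t'$.

This is the setting in which Bronzi, Mondaini and Rosa [1, §4.1] construct statistical solutions. They obtain them by projecting measures on Leray–Hopf trajectories, and they obtain a mean energy inequality. Two basic questions lie behind this theory.

1. Can (1) be strict? For forces in $L^2_tH^{-1}_x$ this is stated as an open problem in [2] and [3].
2. Is every Foias–Prodi statistical solution such a projection? This is asked by Foias, Rosa and Temam [4]; see also [1, §3.1] and [5].

### Previous results

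Equality in (1) is known under additional regularity, such as $u\in L^4_tL^4_x$ (Lions [6]) or Onsager-critical Besov conditions [7]. Leslie and Shvydkoy [8] give conditions excluding concentration of energy.

The best counterexample I know of is due to Cheskidov and Luo [2]. Their solutions have finite dissipation and an energy jump, but the force is only in $L^{2-\varepsilon}_tH^{-1}_x$, outside the class covered by the Leray–Hopf theory. The solutions of Buckmaster and Vicol [9] are not obtained in $L^2_tH^1_x$.

The nonunique Leray–Hopf solutions of [10] and [11] satisfy the energy equality. In OpenAI's recent blowup construction with smooth forcing (see [12]), the energy of the collapsing core tends to zero [13].

On the second question, [4] characterizes the projected statistical solutions with bounded support as limits of convex combinations of Dirac masses on Leray–Hopf solutions.

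### New results

Write $\mathcal N(u)=\partial_tu+\operatorname{div}(u\otimes u)$ and
$$\|g\|_*=\sup\{\langle g,\psi\rangle:\ \psi\in C_c^\infty(\mathbb R^3;\mathbb R^3),\ \operatorname{div}\psi=0,\ \|\nabla\psi\|\le1\}.$$

**Theorem 1.** There are $q>2$ and a smooth divergence-free field $u$ on $\mathbb R^3\times(-\infty,0)$, vanishing for $|X|\ge1$ and for $t\le-1$, such that
$$\int_{-1}^0\big(\|\nabla u\|^q+\|\mathcal N(u)\|_*^q\big)\,dt<\infty,\qquad |u(X,t)|^2\,dX\rightharpoonup\delta_0\quad\text{as }t\uparrow0 .$$

**Theorem 2.** Let $\Omega$ be as above and let $\nu,T,E>0$.

(a) There are $f\in L^q(0,T;V')$ and a Leray–Hopf solution $u$, smooth for $t<T$, with $u(0)=u(T)=0$ and
$$\int_0^T\langle f,u\rangle\,dt-\nu\int_0^T\|\nabla u\|^2dt=E .$$
It is the only Leray–Hopf solution on $[0,T]$ with these data.

(b) There are $f^*\in L^q(0,T;V')$ and an energy-class solution starting from rest for which, with $t'=0$ and any $t\in(0,T]$, the left side of (1) exceeds the right side by $E$.

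(c) On $\mathbb T^3$ there is a $T$-periodic Leray–Hopf solution, with $T$-periodic force in $L^q_{\rm loc}(\mathbb R;V')$, whose time-averaged energy flux through wavenumber $N$ tends to $E/T$ as $N\to\infty$.

A *Foias–Prodi statistical solution* on a compact time interval is a family $(\mu_t)$ of Borel probability measures on $H$ with the following properties (compare [4] and [1, Theorem 4.3]).

- The map $t\mapsto\int\varphi\,d\mu_t$ is measurable for bounded continuous $\varphi$, and continuous for bounded weakly continuous $\varphi$.
- The mean energy is bounded in time and the mean enstrophy is integrable.
- The Liouville equation holds for cylindrical test functions.
- For every nonnegative nondecreasing $\psi\in C^1$ with bounded derivative, $\int\psi(\|u\|^2)\,d\mu_t$ is continuous at the initial time, and in distributions
$$\frac d{dt}\int\psi(\|u\|^2)\,d\mu_t\le2\int\psi'(\|u\|^2)\big(\langle f,u\rangle-\nu\|\nabla u\|^2\big)\,d\mu_t. \tag{2}$$

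**Theorem 3.** On $\mathbb T^3$, for every $\nu>0$, there are a force in $L^2_tV'$ and a Foias–Prodi statistical solution that is not the family of time marginals of any probability measure carried by Leray–Hopf solutions. Its initial measure is carried by two smooth fields.

These theorems settle both questions for the class of forces used in [1]. The forces are singular at one time. The questions remain open for more regular forces, including $f=0$ and the class $L^\infty_tH$ assumed in [4].

### Method

The main flow is a thin horizontal layer that collapses with asymptotically constant energy. It solves the hydrostatic Euler equations up to the vertical derivative of a stress $\tau$. As in convex integration [14], fast oscillations supply this stress.

The new point is that a stress *perpendicular to the vertical shear* can be supplied at arbitrarily small cost in both $L^2_tH^1_x$ and $L^2_tH^{-1}_x$. We use anisotropic rolls aligned with the shear (§3). The cost of a layer flow $U$ is then essentially $\int|\tau\cdot\partial_zU|$ (§4), and we construct a collapsing layer for which this integral is finite (§5).

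The homogenization of velocity inside each roll is suggested by the Prandtl–Batchelor principle. The temporal corrector in §4 follows an idea in [9] and [15].

## 2. Layer flows and the two main propositions

Write $X=(x,z)\in\mathbb R^2\times\mathbb R$ and identify $\mathbb R^2$ with the horizontal vectors. For matrices, $(\operatorname{div}F)_i=\partial_jF_{ij}$. The seminorm $\|\cdot\|_*$ vanishes on gradients, and
$$\|\operatorname{div}F\|_*\le\|F\|,\qquad \|g\|_*\le C\|g\|_{L^{6/5}}.$$

A *layer flow* is a smooth field $U(x,\zeta,t)\in\mathbb R^2$ with compact support in $(x,\zeta)$, locally uniformly in $t$. For such fields, $\nabla$ and $\operatorname{div}$ act in $x$. Put
$$W=\tfrac12\operatorname{div}\int_{\mathbb R}U\,d\zeta-\operatorname{div}\int_{-\infty}^\zeta U,\qquad
\tau=-\partial_t\int_{-\infty}^\zeta U-\operatorname{div}\int_{-\infty}^\zeta U\otimes U-WU .$$
Then
$$\partial_tU+U\cdot\nabla U+W\partial_\zeta U=-\partial_\zeta\tau. \tag{3}$$
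We call $U$ *balanced* if $\partial_t\int U\,d\zeta+\operatorname{div}\int U\otimes U\,d\zeta=0$. In that case $\tau$ vanishes both above and below the support of $U$.

Let $\mathbb P$ be the Leray projection on $\mathbb R^3$. For a function $G(x,\zeta,t)$ write $G^a(X,t)=G(x,z/a,t)$.

**Proposition 4.** There are absolute constants $C,N\ge1$ with the following property. Let $P\ge2$, $0<\mu<1$ and $0<a<2^{-32}$. Let $U$ be a balanced layer flow on a closed interval $I$ of length one, supported in $\{|x|\le P,\ |\zeta|\le P\}$, with $\|U\|_{C^5}\le P$.

Then there is a smooth divergence-free $w$, supported in the slab
$$\mathcal S=\{|x|\le2P,\ |z|\le2Pa\}$$
and vanishing near the endpoints of $I$, such that $u=\mathbb PU^a+w$ and
$$J(t)=\mu a\|\nabla u\|^2+(\mu a^3)^{-1}\|\mathcal N(u)\|_*^2$$
satisfy
$$\int_IJ\,dt\le C\Big(\int|\tau\cdot\partial_\zeta U|\,dx\,d\zeta\,dt+P^N\mu^{1/4}+(P/\mu)^Na^{1/16}\Big), \tag{4}$$
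$$\sup_IJ\le C(P/\mu)^N,\qquad \sup_I\|u-U^a\|^2\le C(P/\mu)^Na^2. \tag{5}$$

For the second proposition fix $\frac38\le\beta\le\frac25$ and $0<\sigma\le\frac1{100}$. Set
$$\alpha=2-4\beta,\qquad\gamma=\alpha+\beta-1=1-3\beta,\qquad s=-t,\qquad\delta=s^\sigma .$$
Consider layer flows of the form
$$U(x,z,t)=s^{\beta-1}\,\mathcal U(\xi,\zeta,s),\qquad \xi=x/s^\beta,\quad\zeta=z/s^\alpha. \tag{6}$$
This scaling preserves the $L^2$ norm. Let $\Lambda=\beta\xi\cdot\nabla_\xi-s\partial_s-\gamma$, $m=\int\mathcal U\,d\zeta$ and $\Sigma=\int\mathcal U\otimes\mathcal U\,d\zeta$. Then $U$ is balanced exactly when
$$\Lambda m+\operatorname{div}\Sigma=0. \tag{7}$$
Its stress is $s^{\gamma-1}\mathcal T$, where
$$\mathcal T=-\Lambda\int_{-\infty}^\zeta\mathcal U-\operatorname{div}\int_{-\infty}^\zeta\mathcal U\otimes\mathcal U-(\mathcal W+\alpha\zeta)\,\mathcal U,\qquad
\mathcal W=\tfrac12\operatorname{div}m-\operatorname{div}\int_{-\infty}^\zeta\mathcal U. \tag{8}$$
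Let $|\cdot|_k$ denote the supremum, at fixed $s$, of all derivatives of order at most $k$ in $\nabla_\xi$, $\partial_\zeta$ and $s\partial_s$.

**Proposition 5.** There is an absolute constant $K\ge14$ such that, for $\beta,\sigma$ as above, there is a balanced layer flow (6), defined for small $s>0$, with
$$\operatorname{supp}\mathcal U\subset\{|\xi|\le5,\ |\zeta|\le3\delta^{-14}\},\qquad|\mathcal U|_5\le C\delta^{-K},$$
$$\lim_{s\to0}\int|\mathcal U|^2\,d\xi\,d\zeta=E_0\in(0,\infty),\qquad\int|\mathcal T\cdot\partial_\zeta\mathcal U|\,d\xi\,d\zeta\le C\delta .$$

## 3. The cell problem

For a horizontal vector $\tau$ define
$$R_c(\tau)=\tau\otimes e_3+e_3\otimes\tau+c\Big(\frac{\tau\otimes\tau}{|\tau|}+|\tau|\,e_3\otimes e_3\Big),\qquad R_c(0)=0 .$$
This map is Lipschitz and positively homogeneous of degree one. Brackets $\langle\cdot\rangle$ denote the mean of a periodic function.

**Lemma 6.** Let $0<\mu<1$ and $L\ge1$, and let $\tau,S$ be horizontal vectors with $|\tau|,|S|\le L$. Suppose that either

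(i) $c=5/3$ and $\tau\cdot S=0$, or

(ii) $c=1$.

Then there are a smooth vector field $Y$, scalar $\Pi$ and matrix field $F$ on $\mathbb R^3$, periodic under a rotated copy of $(2\pi/k)\mathbb Z^3$ with $k\ge1$, such that
$$\langle Y\rangle=0,\qquad\operatorname{div}Y=0,\qquad S\cdot\nabla Y=0,$$
and $Z=Y\otimes Y-R_c(\tau)+\Pi\,\mathrm{Id}-F$ satisfies
$$\langle Z\rangle=0,\qquad\operatorname{div}Z=-Y_3S. \tag{9}$$
Moreover $|Y|+|\nabla Y|+|\Pi|+|F|\le C(L/\mu)^C$, and
$$\mu\langle|\nabla Y|^2\rangle+\mu^{-1}\langle|F|^2\rangle\le CL^4\mu^{1/4}+\begin{cases}0&\text{in case (i)},\\ C|\tau||S|&\text{in case (ii)}.\end{cases} \tag{10}$$

*Proof.* If $\tau=0$, take all fields to be zero. Otherwise put $e=\tau/|\tau|$, and call the spatial variable $y$.

*Case (ii).* Let $b=|\tau|^{1/2}(e+e_3)$, so that $b\otimes b=R_1(\tau)$. Choose a unit vector $n$ perpendicular to $b$ and $S$, and define $k$ by $\mu k^2=|S|+\mu^{1/4}$. Take
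$$Y=\sqrt2\,b\cos(kn\cdot y),\qquad\Pi=0,\qquad F=\sqrt2\,k^{-1}b_3\sin(kn\cdot y)\,S\otimes n .$$
Then $\operatorname{div}(Y\otimes Y)=0$ and $\operatorname{div}F=Y_3S$, which gives (9). The left side of (10) equals $2\mu k^2|\tau|+|\tau||S|^2/(\mu k^2)$, which is at most $3|\tau|(|S|+\mu^{1/4})$.

*Case (i).* Put
$$k=\mu^{-3/8},\qquad\eta=\mu^{1/2},\qquad n_1=\frac{e_3+e}{\sqrt2},\qquad n_2=\frac{e_3-e}{\sqrt2}.$$
Both $n_1$ and $n_2$ are perpendicular to $S$. All functions below depend only on $p_j=k\,n_j\cdot y$, and $\partial_j$ means $\partial/\partial p_j$. Let
$$\psi=\sin p_1\sin2p_2,\qquad Y^\circ=(\partial_2\psi)\,n_1-(\partial_1\psi)\,n_2 .$$
Since $\Delta_p\psi=-5\psi$, we have $Y^\circ\cdot\nabla_pY^\circ+\nabla_p\Pi^\circ=0$, where $\Pi^\circ$ is the mean-zero part of $-\frac12(|Y^\circ|^2+5\psi^2)$. Also
$$\langle Y^\circ\otimes Y^\circ\rangle=n_1\otimes n_1+\tfrac14n_2\otimes n_2=\tfrac38R_{5/3}(e).$$

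Choose a smooth $\pi$-periodic function $\rho$ of mean one, with $0\le\rho\le C/\eta$, supported within distance $\eta$ of $\pi\mathbb Z$. Let $\vartheta$ be the mean-zero periodic primitive of $1-\rho$. It is bounded uniformly in $\eta$. Set
$$\kappa=\frac{\vartheta(p_1)+\frac12\vartheta(2p_2)}{\sqrt2},\qquad\Gamma=\frac{\psi}{\sqrt2}\big(\rho(p_1)\,n_2-\rho(2p_2)\,n_1\big).$$
Since $Y_3^\circ=(\partial_2\psi-\partial_1\psi)/\sqrt2$,
$$Y^\circ_3-Y^\circ\cdot\nabla_p\kappa=\frac{\rho(p_1)\partial_2\psi-\rho(2p_2)\partial_1\psi}{\sqrt2}=\operatorname{div}_p\Gamma. \tag{11}$$
On the support of $\Gamma$ we have $|\psi|\le\eta$, and this support has relative measure $O(\eta)$. Hence $|\Gamma|\le C$ and $\langle|\Gamma|^2\rangle\le C\eta$. Both $\psi$ and $Y^\circ$ have zero mean in each variable separately, so $\langle\Gamma\rangle=0$ and $\langle\kappa Y^\circ\rangle=0$.

With $A^2=\frac83|\tau|$, define
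$$Y=AY^\circ-k^{-1}\kappa S,\qquad\Pi=A^2\Pi^\circ,\qquad F=Ak^{-1}S\otimes\Gamma+k^{-2}\langle\kappa^2\rangle\,S\otimes S .$$
Then $Y$ has the required properties and $\langle Z\rangle=0$. Since
$$\operatorname{div}_y(Y\otimes Y+\Pi\,\mathrm{Id})=-A(Y^\circ\cdot\nabla_p\kappa)\,S,$$
identity (11) gives (9). The left side of (10) is at most
$$C\Big(\mu k^2L+\frac{\mu L^2}{\eta}+\frac{L^3\eta}{\mu k^2}+\frac{L^4}{\mu k^4}\Big)\le CL^4\mu^{1/4}.$$
The pointwise bounds are immediate in both cases. ∎

## 4. Proof of Proposition 4

In this section $O(a^r)$ denotes a quantity bounded by $C(P/\mu)^Ca^r$, with $C$ absolute. Call a force *negligible* if it is a gradient plus $g+\operatorname{div}G$, where $g,G$ are supported in $\mathcal S$ and
$$g=O(a^{3/4}),\qquad G=O(a),\qquad\int_I\|G\|^2dt=O(a^{3+1/16}).$$
We write $\equiv$ for equality up to a negligible force.

Since $|\mathcal S|=O(a)$, we have $\|g\|_*\le C\|g\|_{L^{6/5}}=O(a^{19/12})$. A negligible force therefore contributes $O(a^{1/16})$ to $\int J$ and $O(1)$ to $\sup J$. The conditions on $G$ hold if $G=O(a^{17/16})$. They also hold if $G=O(a)$ and $G$ is supported on a space-time set of measure $O(a^{17/16})$.

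### Step 1. The mean flow

Write $\bar u=\mathbb PU^a=U^a-\nabla\phi$, where $\Delta\phi=(\operatorname{div}U)^a$. Taking the Fourier transform in $x$,
$$\hat\phi(\xi,z)=-\frac a{2|\xi|}\int e^{-|\xi||z-a\zeta|}\,i\xi\cdot\hat U(\xi,\zeta)\,d\zeta .$$
We have $(1+|\xi|)^5\hat U=O(1)$ and $W=-\frac12\int\operatorname{sgn}(\zeta-\zeta')\operatorname{div}U(\zeta')\,d\zeta'$. Differentiating the formula for $\hat\phi$ gives
$$\nabla\phi=O(a),\qquad\nabla_x\nabla\phi=O(a),\qquad-\partial_z\phi=aW^a+O(a^2)\ \text{ on }\mathcal S. \tag{12}$$
The equation for $\phi$ then gives $\partial_z^2\phi=O(1)$. Now
$$\mathcal N(\bar u)+\nabla\big(\partial_t\phi-\tfrac12|\nabla\phi|^2\big)=\partial_tU^a+\bar u\cdot\nabla U^a-U^a\cdot\nabla_x\nabla\phi .$$
The right side is supported in $\mathcal S$. By (3) and (12),
$$\mathcal N(\bar u)\equiv-(\partial_\zeta\tau)^a. \tag{13}$$
We also have
$$\mu a\|\nabla\bar u\|^2\le\mu a\|\nabla U^a\|^2\le C\mu P^5,\qquad\|\nabla\phi\|^2=\int U^a\cdot\nabla\phi=O(a^2). \tag{14}$$

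### Step 2. Splitting the stress

Put $S=\partial_\zeta U$ and
$$\tau'=\frac{(\tau\cdot S^\perp)S^\perp}{|S|^2+\mu^2},\qquad\tau''=\tau-\tau'=\frac{(\tau\cdot S)S+\mu^2\tau}{|S|^2+\mu^2}.$$
These fields are $O(1)$ in $C^2$, and
$$\tau'\cdot S=0,\qquad|\tau'|,|\tau''|\le|\tau|,\qquad|\tau''||S|\le|\tau\cdot S|+\mu|\tau|. \tag{15}$$
We will realize $2\tau'$ and $2\tau''$ alternately in time.

Divide $I$ into an even number of equal intervals $I_j$, of length comparable to $a^{3/4}$. Tile space by boxes with horizontal sides $a^{3/4}$ and height $a^{11/8}$ in $z$. Let $Q$ range over the products of an interval $I_j$ with a box meeting $\{|x|\le P,\ |z|\le Pa\}$. These boxes lie in $\mathcal S$.

Let $\chi_Q\in C_c^\infty(Q)$ be a product of four one-dimensional cutoffs with values in $[0,1]$, each equal to one except within relative distance $a^{1/16}$ of the endpoints. Each derivative in $x$ or $t$ costs a factor $a^{-13/16}$, and each derivative in $z$ costs $a^{-23/16}$. The transition set $\bigcup_Q(Q\cap\{\chi_Q\ne1\})$ has measure $O(a^{17/16})$.

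Take the time cutoffs $\chi_j$ to be translates of one another. Put $\theta=\sum_j(-1)^j\chi_j$, and let $\Theta$ be the primitive of $\theta$ vanishing near both endpoints of $I$. Then $\Theta=O(a^{3/4})$. With $d=\tau'-\tau''$, define the divergence-free field
$$w_0=\Theta(t)\,\big(-\partial_\zeta d,\ a\operatorname{div}d\big)^a .$$

On $\mathcal S$, the vertical components of $\bar u$ and $w_0$ are $O(a)$ and $O(a^{7/4})$ respectively. Hence $\bar u\cdot\nabla w_0$, $w_0\cdot\nabla\bar u$ and $w_0\cdot\nabla w_0$ are all $O(a^{3/4})$. Also $\partial_tw_0=-\theta(\partial_\zeta d)^a+O(a)$. By (13), $\mathcal N(\bar u+w_0)\equiv-(\partial_\zeta(\tau+\theta d))^a$.

Define
$$R=(1+\theta)R_{5/3}(\tau')+(1-\theta)R_1(\tau'').$$
It has Lipschitz constant $O(1)$ in $(x,\zeta)$, and the horizontal part of $Re_3$ is $\tau+\theta d$. Therefore
$$\operatorname{div}(aR^a)-\nabla(aR^a_{33})=(\partial_\zeta(\tau+\theta d))^a+O(a),$$
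and so
$$\mathcal N(\bar u+w_0)\equiv-\operatorname{div}(aR^a). \tag{16}$$

### Step 3. The oscillations

Let $U_Q,S_Q,\tau'_Q,\tau_Q'',\zeta_Q$ be the values at the centre of $Q$. Apply Lemma 6 with shear $S_Q$, using case (i) with stress $2\tau_Q'$ when $j$ is even, and case (ii) with stress $2\tau''_Q$ when $j$ is odd. We may take $L\le CP^C$. Denote the resulting fields by $Y_Q,\Pi_Q,F_Q,Z_Q$ and the corresponding matrix $R_c$ by $R_Q$.

Let $\Psi_Q=\operatorname{curl}(-\Delta)^{-1}Y_Q$ be the periodic mean-zero vector potential. It is $O(1)$ and invariant along $S_Q$. With $y=(X-tU_Q)/a^{3/2}$, set
$$w_Q=a^2\operatorname{curl}\big(\chi_Q\Psi_Q(y)\big)=a^{1/2}\chi_QY_Q(y)+a^2\nabla\chi_Q\times\Psi_Q(y),$$
and let $w=w_0+\sum_Qw_Q$. The $w_Q$ have disjoint supports, and
$$w_Q=a^{1/2}\chi_QY_Q+O(a^{9/16}),\qquad\nabla w_Q=a^{-1}\big(\chi_Q\nabla_yY_Q+O(a^{1/16})\big). \tag{17}$$

We will use the following integration by parts. Let $h(y)=O(1)$ be smooth and of mean zero, with the periodicity of Lemma 6. Let $b$ be supported in $Q$, with $\nabla_X^ib=O(a^{r-23i/16})$ for $i\le32$. Then
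$$b\,h(y)=\operatorname{div}G+g,\qquad G=O(a^{r+3/2}),\quad g=O(a^{r+2}), \tag{18}$$
with $G,g$ supported in $Q$.

To see this, note that $\mathbf h=\nabla\Delta^{-1}h$ has mean zero and $\sup|\mathbf h|\le C\sup|h|$, because the gradient of the periodic Green function is integrable and $k\ge1$. Moreover
$$bh=\operatorname{div}(a^{3/2}b\,\mathbf h)-a^{3/2}\nabla b\cdot\mathbf h .$$
The last term has the original form with a gain of $a^{1/16}$. Applying this identity 32 times proves (18). In particular, a sum over $Q$ of such terms is negligible when $r\ge-7/16$.

### Step 4. The residual

Let $L_Q=U_Q+(z/a-\zeta_Q)S_Q$. The box $Q$ has height $a^{3/8}$ in $\zeta$, so Taylor's formula and (12) give
$$\bar u+w_0=L_Q+O(a^{3/4})\quad\text{on }Q .$$
Replacing $\bar u+w_0$ by $L_Q$ in its tensor products with $w_Q$ changes the stress by $O(a^{5/4})$. With $D_Q=\partial_t+L_Q\cdot\nabla$, (17) therefore gives
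$$\mathcal N(u)\equiv\mathcal N(\bar u+w_0)+\sum_Q\Big[D_Qw_Q+a^{-1}(w_Q)_3S_Q+\operatorname{div}(a\chi_Q^2Y_Q\otimes Y_Q)\Big].$$

We treat the terms in the bracket, dropping the index $Q$. Since $Dy$ is parallel to $S$, the operator $D$ annihilates $Y(y)$ and $\Psi(y)$. Thus
$$Dw=a^{1/2}(D\chi)Y+a^2(D\nabla\chi)\times\Psi .$$
As $D$ contains no $z$ derivative, this is negligible by (18) with $r=-5/16$. Next, by (9),
$$a^{-1}w_3S=a^{-1/2}\chi Y_3S+a(\nabla\chi\times\Psi)_3S=-\operatorname{div}(a\chi Z)+aZ\nabla\chi+a(\nabla\chi\times\Psi)_3S .$$
The last two terms are negligible by (18) with $r=-7/16$. Finally,
$$\chi^2Y\otimes Y-\chi Z=(\chi^2-\chi)Y\otimes Y+\chi\,(R_Q-\Pi\,\mathrm{Id}+F).$$
The first term on the right is supported in the transition set, and the term with $\Pi$ produces a gradient.

The difference $\sum_Q\chi_QR_Q-R^a$ is $O(1)$ on the transition set and $O(a^{3/8})$ elsewhere. So the terms $R_Q$ cancel (16) up to a negligible force, and
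$$\mathcal N(u)\equiv\operatorname{div}\Big(a\sum_Q\chi_QF_Q(y)\Big). \tag{19}$$

### Step 5. The cost

Note that $w_0=O(a^{3/4})$ and $\nabla w_0=O(a^{-1/4})$. Together with (14), (17) and (19), this proves (5).

For (4), apply (18) with $b=\chi_Q^2$. It allows us to replace $|\nabla_yY_Q|^2$ and $|F_Q|^2$ by their means in integrals against $\chi_Q^2$. We obtain
$$\int_IJ\le C\sum_Q\frac{|Q|}a\Big(\mu\langle|\nabla Y_Q|^2\rangle+\mu^{-1}\langle|F_Q|^2\rangle\Big)+C\mu P^5+O(a^{1/16}).$$
Here $|Q|/a$ is the volume of $Q$ in the variables $(x,\zeta,t)$. By (10) and (15), the sum is at most $CP^C\mu^{1/4}$ plus an absolute constant times a Riemann sum of $|\tau\cdot S|$. That Riemann sum differs from the integral by $O(a^{3/8})$. This proves (4). ∎

## 5. Proof of Proposition 5

In this section implicit constants are independent of $s$, and $s$ is small. Write $r=|\xi|$.

### Step 1. The vertical moments

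Let $c^2=\beta(1-\beta)=2\beta^2+\gamma\beta$. On $\mathcal A=\{1<r<2\}\cup\{3<r<4\}$ put
$$v=-\beta\xi+\omega\xi^\perp,$$
where $\omega=c$ on the first annulus and $\omega=-c$ on the second. Choose a nonzero radial $h\in C_c^\infty(\mathcal A)$ with
$$0\le h\le\tfrac14,\qquad\int_0^\infty r^{3-1/\beta}\omega h\,dr=0 .$$
This is possible because $\omega$ takes both signs. The function
$$b(r)=\beta^{-1}r^{1/\beta-4}\int_0^r\varrho^{3-1/\beta}(\omega h)(\varrho)\,d\varrho$$
is then supported in $[1,4]$, and $\Lambda(b\,\xi^\perp)=\omega h\,\xi^\perp$.

For a radial function $j$ and constants $\gamma_*,c_*$, direct differentiation gives
$$(\beta\xi\cdot\nabla-\gamma_*)(-\beta j\xi)+\operatorname{div}\big(j(\beta^2\xi\otimes\xi+c_*^2\xi^\perp\otimes\xi^\perp)\big)=(2\beta^2+\gamma_*\beta-c_*^2)\,j\xi, \tag{20}$$
$$\operatorname{div}\big(j(\xi\otimes\xi^\perp+\xi^\perp\otimes\xi)\big)=(rj'+4j)\,\xi^\perp .$$
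It follows that $\Lambda(hv)+\operatorname{div}(h\,v\otimes v)=-\omega h\,\xi^\perp$.

Choose a radial $\chi\in C_c^\infty(\{\frac12<r<5\})$ equal to one on $\{1\le r\le4\}$, and define
$$\Sigma_1=\beta^2\xi\otimes\xi+(c^2+\sigma\beta)\,\xi^\perp\otimes\xi^\perp,$$
$$m=hv+b\,\xi^\perp-3\delta\beta\chi^2\xi,\qquad\Sigma=h\,v\otimes v+3\delta\chi^2\Sigma_1. \tag{21}$$
This pair satisfies (7); for the terms containing $\delta$, use (20) with $\gamma_*=\gamma+\sigma$.

We will construct $\mathcal U=\mathcal U^0+\mathcal U^1+\mathcal U^2+\mathcal U^3$ with exactly these moments. It is then balanced, and its squared $L^2$ norm tends to $E_0=\int h|v|^2d\xi>0$.

### Step 2. The main layer

Choose a radial $\chi_0\in C_c^\infty(\mathcal A)$, with $0\le\chi_0\le1$ and $\chi_0=1$ on $\operatorname{supp}h$. Choose $g\in C_c^\infty(0,2)$ with $\int g^2=\int g^3=1$, by slightly rescaling the height and width of a smooth approximation to $\mathbf 1_{(0,1)}$. Put
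$$\mathcal U^0=\chi_0\,v\,g\Big(\frac\zeta{h+\delta}\Big).$$
It is supported in $0<\zeta<1$, and $|\mathcal U^0|_k=O(\delta^{-k})$.

Define $\mathcal W^0,\mathcal T^0$ by (8), with $\mathcal U^0$ in place of $\mathcal U$ but with the prescribed $m$ from (21). Then $|\mathcal T^0|_k=O(\delta^{-k-1})$ and
$$-\partial_\zeta\mathcal T^0=(\Lambda+\alpha)\mathcal U^0+\mathcal U^0\cdot\nabla\mathcal U^0+(\mathcal W^0+\alpha\zeta)\partial_\zeta\mathcal U^0 .$$
Let $e(\xi,s)=\int\mathcal T^0\cdot\partial_\zeta\mathcal U^0\,d\zeta$. Integrating by parts and using $\alpha/2-\gamma=\beta$,
$$2e=-s\partial_s\int|\mathcal U^0|^2d\zeta+\operatorname{div}\int(\beta\xi+\mathcal U^0)|\mathcal U^0|^2d\zeta .$$
By the choice of $g$,
$$\int|\mathcal U^0|^2d\zeta=(h+\delta\chi_0^2)|v|^2,\qquad\int\mathcal U^0|\mathcal U^0|^2d\zeta=(h+\delta\chi_0^3)|v|^2v .$$
Radial multiples of $\xi^\perp$ are divergence-free. Hence
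$$2e=-\sigma\delta\chi_0^2|v|^2+\delta\operatorname{div}\big(\beta(\chi_0^2-\chi_0^3)|v|^2\xi\big)=O(\delta). \tag{22}$$

### Step 3. Correctors

By (22), $\mathcal T^0\cdot\partial_\zeta\mathcal U^0$ has small vertical integral. To make the product small pointwise, we add a large stress perpendicular to $v$ and tilt the velocity slightly in that direction. Two thick, weak layers, one above and one below, generate the large stress.

Set
$$M=\delta^{-6},\qquad B=\delta^{-14},\qquad\lambda=1-2\beta-6\sigma>0 .$$
Choose $n\in C_c^\infty(\mathcal A;\mathbb R^2)$ equal to $v^\perp/r^2$ near $\operatorname{supp}\chi_0$. There $n$ is homogeneous of degree $-1$, and
$$n\ne0,\qquad n\cdot v=0,\qquad\operatorname{div}n=0,\qquad-\Lambda(Mn)=\lambda Mn. \tag{23}$$
Fix $\varphi\in C_c^\infty(0,1)$ with $\int\varphi=1$, and define
$$\mathcal U^1=-\frac n{\lambda M|n|^2}\int_0^\zeta\big(\mathcal T^0\cdot\partial_\zeta\mathcal U^0-e\varphi\big)\,d\zeta'. \tag{24}$$
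Extended by zero, this is smooth and supported in $\operatorname{supp}\chi_0\times[0,1]$. It satisfies $|\mathcal U^1|_k=O(\delta^{4-k})$. Next let
$$\mathcal U^2=\frac{Mn}B\,\varphi\Big(\frac\zeta B+2\Big)+\frac1B\Big(m-Mn-\int(\mathcal U^0+\mathcal U^1)\,d\zeta\Big)\varphi\Big(\frac\zeta B-1\Big).$$
The sum $\mathcal U'=\mathcal U^0+\mathcal U^1+\mathcal U^2$ has vertical integral $m$.

It remains to correct the second moment. Every term of $\mathcal U'$ is either supported where $\chi=1$ or contains the explicit factor $\chi^2$. Since $M^2/B=\delta^2$, we can write
$$\Sigma-\int\mathcal U'\otimes\mathcal U'\,d\zeta=\delta\chi^2\Xi,\qquad\big|\Xi-(3\Sigma_1-\chi_0^2\,v\otimes v)\big|_1=O(\delta),$$
with $\Xi$ smooth and symmetric on $\{\frac12\le r\le5\}$. As $v\otimes v\le2\Sigma_1$, the matrix $\Xi$ is uniformly positive definite for small $s$.

Choose $\mathbf g\in C_c^\infty((0,1);\mathbb R^2)$ with $\int\mathbf g=0$ and $\int\mathbf g\otimes\mathbf g=\mathrm{Id}$, and put
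$$\mathcal U^3=(\delta/B)^{1/2}\chi\,\Xi^{1/2}\,\mathbf g\Big(\frac\zeta B-2\Big).$$
Its support is disjoint from that of $\mathcal U'$. Thus $\mathcal U=\mathcal U'+\mathcal U^3$ has exactly the moments (21).

The support bound is clear. The formulas also give $|\mathcal U|_5=O(\delta^{-K})$ with $K$ absolute, because every power of $\delta$ in them is fixed.

### Step 4. The integral of $|\mathcal T\cdot\partial_\zeta\mathcal U|$

The integrand is supported in two regions.

*The main layer* $\operatorname{supp}\chi_0\times[0,1]$. The lower part of $\mathcal U^2$ contributes $Mn$ to $\int_{-\infty}^\zeta\mathcal U$ and $\delta^2(\int\varphi^2)\,n\otimes n$ to $\int_{-\infty}^\zeta\mathcal U\otimes\mathcal U$. It contributes nothing to $\mathcal W-\mathcal W^0$, since $\operatorname{div}n=0$. All terms of (8) containing $\mathcal U^1$ are $O(\delta^3)$. By (23),
$$\mathcal T=\lambda Mn+\mathcal T^0+O(\delta^2).$$
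Using $n\cdot\partial_\zeta\mathcal U^0=0$, (24) and (22), we get
$$\mathcal T\cdot\partial_\zeta\mathcal U=e\varphi+\mathcal T^0\cdot\partial_\zeta\mathcal U^1+O(\delta^2)\,|\partial_\zeta\mathcal U|=O(\delta).$$
This region has bounded volume.

*The thick layers* $B\le|\zeta|\le3B$. Here
$$\mathcal U=\mathcal U^2+\mathcal U^3=(\delta/B)^{1/2}\,G(\xi,\zeta/B,s),\qquad|G|_1=O(1).$$
In (8), therefore, $\mathcal W+\alpha\zeta=O(B)$ and $\mathcal T=O(\delta^{-1}+(\delta B)^{1/2})=O((\delta B)^{1/2})$. The integral of $|\partial_\zeta\mathcal U|$ over this region is $O((\delta/B)^{1/2})$. So this region also contributes $O(\delta)$. ∎

## 6. Proof of Theorem 1

### Assembly

With $N,K$ from Propositions 4 and 5, choose
$$\varepsilon=\frac1{1000N},\qquad\sigma=\frac\varepsilon{8NK},\qquad\beta=\frac{3+\varepsilon}8,\qquad\alpha=\frac{1-\varepsilon}2 .$$
Let $U$ be the flow (6) given by Proposition 5. For each small dyadic number $s$, consider
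$$\tilde U(x,\zeta,t)=s^{1-\beta}U(s^\beta x,s^\alpha\zeta,st),\qquad t\in[-2,-1].$$
This is a balanced layer flow. It satisfies the hypotheses of Proposition 4 with $P=Cs^{-K\sigma}$, and its stress obeys $\int|\tilde\tau\cdot\partial_\zeta\tilde U|\le Cs^\sigma$.

Apply Proposition 4 with
$$a=s^{\alpha-\beta}\le s^{1/10},\qquad\mu=s^{1-2\alpha}=s^\varepsilon,$$
and call the resulting field $\tilde u$. By (4) and (5),
$$\int J\le C\big(s^\sigma+s^{\varepsilon/4-NK\sigma}+s^{1/160-N(K\sigma+\varepsilon)}\big)\le Cs^\sigma,\qquad\sup J\le Cs^{-1}.$$

On $[-2s,-s]$ define $u(X,t)=s^{\beta-1}\tilde u(X/s^\beta,t/s)$. Near each dyadic time $u=\mathbb PU$. The pieces therefore form a smooth field $u=\mathbb PU+w$ on an interval $[-s_1,0)$.

Scaling multiplies $\|\nabla\tilde u\|^2$ by $s^{3\beta-2}=\mu a/s$, and $\|\mathcal N(\tilde u)\|_*^2$ by $s^{7\beta-4}=1/(\mu a^3s)$. Hence
$$\|\nabla u(t)\|^2+\|\mathcal N(u)(t)\|_*^2=s^{-1}J(t/s).$$
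On $[-2s,-s]$ this quantity has integral at most $Cs^\sigma$ and supremum at most $Cs^{-2}$. For $q=2+\sigma/2$, its $(q/2)$-th power has integral at most $Cs^{\sigma/2}$. This is summable over dyadic $s$.

Scaling multiplies squared $L^2$ norms by $s^{5\beta-2}=1/a$. By (5),
$$\|u(t)-U(t)\|^2\le C(P/\mu)^Na\longrightarrow0 .$$
The supports of $U$ and $w$ lie in a ball of radius $Cs^{\beta-K\sigma}\to0$. Thus $|u(t)|^2dX\rightharpoonup E_0\delta_0$ and $\|u(t)\|^2\to E_0$.

### Localization

Decrease $s_1$ so that $U$ and $w$ are supported in $\{|X|\le\frac14\}$. Write $\mathbb PU=\operatorname{curl}A$ with $A=\operatorname{curl}(-\Delta)^{-1}U$. For $|X|\ge\frac12$,
$$|\nabla^jA|\le C_j\|U\|_{L^1}|X|^{-2-j},\qquad|\partial_tA|\le C\|\partial_tU\|_{L^1}|X|^{-2}.$$
Here $\|U\|_{L^1}\to0$. Also $\|\partial_tU\|_{L^1}\le C|t|^{-\beta-2K\sigma}$, which belongs to $L^q_t$.

Let $\eta\in C_c^\infty(\{|X|<1\})$ equal one for $|X|\le\frac12$, and put $u'=\operatorname{curl}((1-\eta)A)$. Then $u-u'$ is supported in the unit ball, and $u'\to0$ in $H^1\cap L^\infty$. Moreover
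$$\|\mathcal N(u-u')-\mathcal N(u)\|_*\le C\|(1-\eta)\partial_tA\|+C\|u'\|_{L^\infty}(\|u\|+\|u'\|)\in L^q_t .$$
Replace $u$ by $u-u'$. Multiply by a smooth time cutoff that vanishes near $-s_1$ and equals one near $0$, and extend by zero to earlier times.

Finally, the transformations
$$u\mapsto b\,u(\lambda X,b\lambda t),\qquad b,\lambda>0, \tag{25}$$
preserve the finiteness of both integrals in Theorem 1 and multiply the energy by $b^2\lambda^{-3}$. Take $b^2=\lambda^3/E_0$ with $\lambda$ large. ∎

## 7. Proof of Theorem 2

Use (25) and a translation to obtain a field $u$ that is supported in a small ball inside $\Omega$, vanishes near $t=0$, and concentrates at time $T$ with $\frac12\|u(t)\|^2\to E$. A compactly supported divergence-free field has mean zero, so this is also admissible on $\mathbb T^3$.

Any $\psi\in V$ agrees on that ball with a compactly supported divergence-free field on $\mathbb R^3$ of $H^1$ norm at most $C\|\psi\|_V$. To obtain it, cut $\psi$ off and correct the divergence in an annulus with Bogovskiĭ's operator. Hence $\|\mathcal N(u)\|_{V'}\le C\|\mathcal N(u)\|_*$, and
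$$f:=\mathcal N(u)-\nu\Delta u\in L^q(0,T;V').$$

(a) Concentration implies $u(t)\rightharpoonup0$ as $t\uparrow T$. With $u(T)=0$, the field $u$ is an energy-class solution. It satisfies the energy equality before $T$, and letting $t\uparrow T$ gives the stated defect $E$. In particular (1) holds for all $t'\le t$. Weak–strong uniqueness on each $[0,T']$ with $T'<T$, together with weak continuity at $T$, gives uniqueness.

(b) Let $u^*(t)=-u(T-t)$. Then $\mathcal N(u^*)(t)=\mathcal N(u)(T-t)$, so $f^*=\mathcal N(u^*)-\nu\Delta u^*\in L^q(0,T;V')$. The field $u^*$ is smooth for $t>0$, with $u^*(0)=0$ and $\frac12\|u^*(t)\|^2\to E$ as $t\downarrow0$. Let $t'\downarrow0$ in its energy equality on $[t',t]$.

(c) Extend $u$ and $f$ from (a) periodically. The result is a Leray–Hopf solution. Let $P_N$ be the projection onto wavenumbers at most $N$. Testing the equation with $P_Nu$ over one period gives
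$$\frac1T\int_0^T\langle u\cdot\nabla u,P_Nu\rangle\,dt=\frac1T\int_0^T\big(\langle f,P_Nu\rangle-\nu\|\nabla P_Nu\|^2\big)dt\longrightarrow\frac ET .\qquad∎$$

## 8. Proof of Theorem 3

We construct two energy-class solutions $u_1,u_2$ on $[-T,T]$ with the same force. At time zero, a downward energy jump of $u_1$ will hide an upward jump of $u_2$.

**Before time zero.** By Theorem 1 and (25), there is a smooth divergence-free field $A$ on $\mathbb T^3\times(-\infty,0)$ with $A\in L^2_tV$ and $\mathcal N(A)\in L^2_tV'$, such that
$$\|A(t)\|^2\to1,\qquad A(t)\rightharpoonup0\qquad\text{as }t\uparrow0 .$$
On $[-T,0)$ set $u_1=A$ and $f=\mathcal N(A)-\nu\Delta A$.

Fix a smooth $b_0\in V$ with $\|b_0\|^2=\frac1{16}$. Let $b$ be a Leray–Hopf solution on $[-T,0]$ with force $f$ and initial value $b_0$. For small $T$, the energy inequality and the weak formulation give
$$\|b(t)\|^2\le\tfrac18\ \text{ on }[-T,0],\qquad\langle b(0),b_0\rangle=\tfrac1{16}+O(T^{1/2})>0. \tag{26}$$
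Set $u_2=b$ on $[-T,0]$.

**After time zero.** Continue $b$ on $[0,T]$ as an unforced Leray–Hopf solution starting from $b(0)$. It is strongly continuous from the right at $0$. Put
$$A^*(t)=-2^{-1/2}A(-2^{-1/2}t),\qquad t>0 .$$
Then $A^*\in L^2_tV$ and $\mathcal N(A^*)\in L^2_tV'$. As $t\downarrow0$, we have $A^*\rightharpoonup0$ and $\|A^*\|^2\to\frac12$. By Fubini's theorem,
$$\int_{\mathbb T^3}\int_0^T\big\||b|\,|A^*(\cdot-y)|\big\|^2dt\,dy=\int_0^T\|b\|^2\|A^*\|^2dt<\infty .$$
After translating $A^*$ by a suitable $y$, we may thus assume $b\otimes A^*\in L^2_{t,x}$. On $(0,T]$ define
$$u_2=b+A^*,\qquad f=\mathcal N(A^*)-\nu\Delta A^*+\operatorname{div}(b\otimes A^*+A^*\otimes b)\in L^2_tV' .$$
On $[0,T]$ let $u_1$ be a Leray–Hopf solution with this force and $u_1(0)=0$.

Both $u_1$ and $u_2$ are weakly continuous at $0$. They are therefore energy-class solutions on $[-T,T]$ with the same force. Their energies satisfy
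$$\lim_{t\uparrow0}\|u_1\|^2=1,\qquad\lim_{t\downarrow0}\|u_1\|^2=0,\qquad\lim_{t\downarrow0}\|u_2\|^2=\|b(0)\|^2+\tfrac12\in[\tfrac12,\tfrac58]. \tag{27}$$

**The statistical solution.** Let
$$\mu_t=\tfrac12\delta_{u_1(t)}+\tfrac12\delta_{u_2(t)} .$$
The Liouville equation follows from the chain rule along each trajectory. The measurability, continuity and moment conditions are immediate. It remains to check (2).

Each $u_i$ satisfies the distributional energy inequality on $(-T,0)$ and on $(0,T)$. For $u_2$ on $(0,T)$, this follows by adding the inequality for $b$ to the identities for $\frac12\|A^*\|^2$ and $\langle b,A^*\rangle$, which are valid because $A^*$ is smooth there. Mollifying $\|u_i\|^2$ in time and applying the chain rule gives (2) on each of the two open intervals.

The right side of (2) is integrable on $(-T,T)$. So it suffices to check that $\int\psi(\|u\|^2)\,d\mu_t$ does not jump upward at zero. By (27) and the monotonicity of $\psi$,
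$$\lim_{t\downarrow0}\int\psi(\|u\|^2)\,d\mu_t\le\frac{\psi(0)+\psi(5/8)}2\le\frac{\psi(1)+\psi(0)}2\le\liminf_{t\uparrow0}\int\psi(\|u\|^2)\,d\mu_t .$$
Thus $(\mu_t)$ is a Foias–Prodi statistical solution.

**It is not projected.** Suppose a probability measure carried by Leray–Hopf solutions had the marginals $\mu_t$. Then some Leray–Hopf solution $u$ would satisfy $u(0)=b(0)$ and $u(t)\in\{u_1(t),u_2(t)\}$ for every rational $t$.

By (26), $\langle u(0),b_0\rangle>0=\langle u_1(0),b_0\rangle$. Weak continuity then forces $u=u_2$ on a neighbourhood of zero. In (1), let $t'\uparrow0$ through admissible times and let $t\downarrow0$. By (26) and (27) this gives $\frac12\le\frac18$, a contradiction. ∎

## References

1. A. Bronzi, C. Mondaini, R. Rosa, *Abstract framework for the theory of statistical solutions*, J. Differential Equations 260 (2016); arXiv:1503.06625.
2. A. Cheskidov, X. Luo, *Anomalous dissipation, anomalous work, and energy balance for the Navier–Stokes equations*, arXiv:1910.04204.
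3. B. Gess, D. Heydecker, Z. Wu, *Landau–Lifshitz–Navier–Stokes equations: large deviations and relationship to the energy equality*, arXiv:2311.02223.
4. C. Foias, R. Rosa, R. Temam, *Properties of time-dependent statistical solutions of the three-dimensional Navier–Stokes equations*, Ann. Inst. Fourier 63 (2013); arXiv:1111.6257.
5. D. Gallenmüller, R. Wagner, E. Wiedemann, *Probabilistic descriptions of fluid flow: a survey*, arXiv:2303.04419.
6. J.-L. Lions, *Sur la régularité et l'unicité des solutions turbulentes des équations de Navier Stokes*, Rend. Sem. Mat. Univ. Padova 30 (1960).
7. A. Cheskidov, P. Constantin, S. Friedlander, R. Shvydkoy, *Energy conservation and Onsager's conjecture for the Euler equations*, Nonlinearity 21 (2008).
8. T. Leslie, R. Shvydkoy, *The energy measure for the Euler and Navier–Stokes equations*, Arch. Ration. Mech. Anal. 230 (2018).
9. T. Buckmaster, V. Vicol, *Nonuniqueness of weak solutions to the Navier–Stokes equation*, Ann. of Math. 189 (2019).
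10. D. Albritton, E. Brué, M. Colombo, *Non-uniqueness of Leray solutions of the forced Navier–Stokes equations*, Ann. of Math. 196 (2022).
11. T. Y. Hou, X. Qin, P. Song, W. Zhang, *A viscous cascade construction of nonunique Leray–Hopf solutions to the unforced 3D Navier–Stokes equations*, arXiv:2611.06117.
12. *A simplified proof of finite-time blowup of Navier–Stokes with smooth forcing*, arXiv:2611.41379.
13. *The positive defect problem: target and admissibility criteria for a programmatic search for unforced Navier–Stokes blowup*, arXiv:2609.23868.
14. C. De Lellis, L. Székelyhidi Jr., *Dissipative continuous Euler flows*, Invent. Math. 193 (2013).
15. A. Cheskidov, X. Luo, *Sharp nonuniqueness for the Navier–Stokes equations*, Invent. Math. 229 (2022).
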